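# Isoperimetric and isocapacitary mass in all dimensions, and Schoen's conjecture for limits of isoperimetric regions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute Huisken's isoperimetric mass and Jauregui's isocapacitary mass of asymptotically flat manifolds in every dimension $n\ge3$, at the optimal decay rate and with no sign condition on the scalar curvature. Both equal the ADM mass $m$ when $m\ge0$. When $m<0$, they equal $0$ and $m/(n-1)$ respectively. We also prove Schoen's conjecture for limits of isoperimetric regions in all dimensions at the optimal decay rate, and we find the exact scalar curvature threshold for uniqueness of large isoperimetric regions.

## 1. Introduction

### Setting

Let $n\ge3$, let $\omega$ be the volume of the unit ball in $\mathbb R^n$, and put $\kappa=n(n-1)\omega/2$. Throughout, $(M,g)$ is a smooth, connected, complete $n$-manifold with compact, possibly empty, boundary. Outside a compact set it has a chart onto the exterior of a ball, in which $g=\delta+\sigma$ and
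$$|\sigma|+|x||\partial\sigma|=O(|x|^{-\tau}),\qquad \tau>\tfrac{n-2}2 .$$
The scalar curvature $R$ is integrable. We say that $g$ has *$C^2$ decay* if also $|x|^2|\partial^2\sigma|=O(|x|^{-\tau})$. The ADM mass is
$$m=\frac1{4\kappa}\lim_{t\to\infty}\int_{|x|=t}Y(\sigma)\cdot\frac x{|x|},\qquad Y(\sigma)^i=\partial_j\sigma_{ij}-\partial_i\operatorname{tr}\sigma .$$

We write $V$ and $P$ for volume and perimeter with respect to $g$. If $\partial M\neq\emptyset$, then $P(\Omega)$ is the interior perimeter plus the area of the part of $\partial M$ not covered by $\Omega$. For a region containing $\partial M$ this is the area of the outer boundary, as in [CESY].

The *volume radius* $r$ of $\Omega$ is defined by $V(\Omega)=\omega r^n$. An *isoperimetric region* minimizes $P$ among sets of its volume. We write $\mathcal B_t$ for the compact part of $M$ bounded by $\{|x|=t\}$, and $B_s(y)$ for Euclidean balls.

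For compact $K$ and $1<p<n$, let $\operatorname{Cap}_p(K)$ be the infimum of $\int|\nabla u|^p\,dV$ over *admissible* functions: $u\in C_c^\infty(M)$ with $0\le u\le1$ and $u=1$ on $K$. Lipschitz functions give the same infimum. Define radii $c_p(K)$ by
$$P(K)=n\omega\,c_1^{n-1},\qquad \operatorname{Cap}_p(K)=n\omega\,a^{p-1}c_p^{n-p},\qquad a=\frac{n-p}{p-1}.$$
For $1\le p<n$ put
$$\gamma=\frac{p(n-1)}{2((n-3)p+2)},\qquad m_p(K)=\frac{V(K)-\omega c_p^n}{\gamma\,n\omega\,c_p^2},\qquad \mathfrak m_p=\sup_{\{K_j\}}\limsup_{j\to\infty}m_p(K_j).$$
The supremum runs over exhaustions of $M$ by compact sets, of finite perimeter if $p=1$. Then $\mathfrak m_1$ is Huisken's isoperimetric mass [H] and $\mathfrak m_2$ is Jauregui's capacity-volume mass [J]. For $n=3$, the $\mathfrak m_p$ are the masses of Benatti–Fogagnolo–Mazzieri [BFM].

### Previous results

**Mass.** A computation on centered balls, due to Miao and Fan–Shi–Tam [FST], gives $\mathfrak m_1\ge m$.

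For $n=3$, $R\ge0$ and minimal boundary, equality was proved by Jauregui–Lee [JL] and by Chodosh–Eichmair–Shi–Yu [CESY]. This was extended to $C^1$ decay and to $p>1$ (see [BFM]), and recently to $C^0$ asymptotics [BF]. These results all concern $n=3$ and $R\ge 0$, and rest on the monotonicity of Hawking-type masses. For $n\ge4$, equality was known for metrics asymptotic to Schwarzschild with $m>0$, by Eichmair–Metzger [EM].

Jauregui–Lee–Unger [JLU] showed that $\mathfrak m_1\ge0$ always holds, and asked for its value on negative mass Schwarzschild. Jauregui [J] asked whether $\mathfrak m_2\ge m$ holds without a sign condition on $R$.

**Large isoperimetric regions.** Existence for $m>0$ and horizon boundary is in [CCE]. These regions were shown to be centered spheres in three settings:

- for Schwarzschild asymptotics [EM];
- for $n=3$ and $R\ge0$ [CESY];
- for $n=3$ under a different condition on $R$ [Y].

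Schoen conjectured that an asymptotically flat $3$-manifold with $R\ge0$ that contains a noncompact area-minimizing boundary is flat. Chodosh and Eichmair proved this in [CCE]. Eichmair–Koerber [EK1] showed that the statement fails for $4\le n\le7$, but holds for boundaries that are limits of isoperimetric regions, provided $\tau>n-3$. They left the full range $\tau>(n-2)/2$ open and noted that it would require a different method.

### New results

**Theorem 1.** For all $n\ge3$ and $1\le p<n$,
$$\mathfrak m_p=\begin{cases}m&\text{if } m\ge0,\\ 0&\text{if } m<0 \text{ and } p<2,\\ \dfrac{2(p-1)}{p(n-1)}\,m&\text{if } m<0\text{ and } p\ge2.\end{cases}$$

This answers both questions above. Unlike $\mathfrak m_1$, the mass $\mathfrak m_2$ always determines $m$.

**Theorem 2.** Let $m>0$. For all large $r$, isoperimetric regions of volume $\omega r^n$ exist. Each contains $\mathcal B_{r/2}$, and its outer boundary is a single smooth constant mean curvature sphere. After scaling by $1/r$, these spheres converge in $C^{1,\alpha}$ to the centered unit sphere as $r\to\infty$, for some $\alpha\in(0,1)$.

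**Corollary 3.** Let $n\ge3$ and $\tau>(n-2)/2$. Suppose that $g$ has $C^2$ decay, $R\ge0$, and $\partial M$ is empty or minimal. If isoperimetric regions converge locally to a set whose boundary is noncompact and area-minimizing, then $(M,g)$ is Euclidean space.

**Theorem 4.** Let $m>0$, let $g$ have $C^2$ decay, and put $\Theta=\limsup_{|x|\to\infty}|x|^nR(x)$.

(a) If $\Theta<2n(n-1)m$, then the isoperimetric region of each sufficiently large volume is unique.

(b) For every $m>0$ and every finite $\Theta\ge2n(n-1)m$, there is such a metric on $\mathbb R^n$, with $R\ge0$, for which uniqueness fails along a sequence of volumes tending to infinity.

For $n=3$, the examples in (b) satisfy the hypotheses of [CESY, Theorem 1.1] as stated in the 2016 arXiv version. The uniqueness assertion there therefore needs an additional hypothesis, such as the bound in (a). The centering result of that paper is unaffected.

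All of these results rest on one inequality. Let $w(\xi)=(1-|\xi|^2)_+$, and let $|\cdot|$ denote Lebesgue measure in the chart.

**Theorem 5.** There is $c=c(n)>0$ with the following property. For every $\Omega\subset M$ with finite perimeter and volume $\omega r^n$, there is $y\in\mathbb R^n$ such that
$$P(\Omega)\ge n\omega r^{n-1}-\kappa m\,r\,w(y/r)+c\,r^{-n-1}|\Omega\triangle B_r(y)|^2-o(r).$$
The error is uniform in $\Omega$ as $r\to\infty$. The mass may have either sign.

### Method

The key idea comes from [CESY, §§4–5]. An integration by parts converts the isoperimetric deficit of an off-center ball into a mass integral, so a ball that misses the center has Euclidean deficit. For balls that enclose the center, a related expansion appears in [EK2].

In [CESY], the passage from balls to isoperimetric regions uses the Hawking mass and is confined to dimension three. We pass from balls to *arbitrary* sets, using the Fusco–Julin inequality [FJ] and a Hardy-type estimate. This step needs no curvature estimates and no regularity.

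## 2. Proof of Theorem 5

Decreasing $\tau$, we assume $\frac{n-2}2<\tau<\frac{n-1}2$. Then $\tau<n-2$ and
$$e:=s^{n-1-2\tau}=o(s)\qquad\text{as } s\to\infty.$$

For large $L$, cut off $\sigma$ so that it vanishes for $|x|\le L$ and is unchanged for $|x|\ge2L$. This gives a *model metric* on $\mathbb R^n$, still written $g=\delta+\sigma$, with
$$|\sigma|\le C\varphi,\qquad|\partial\sigma|\le C\varphi/\ell,\qquad\text{where }\ \ell=(L^2+|x|^2)^{1/2},\quad\varphi=\ell^{-\tau}.$$
Here $C$ is independent of $L$. For fixed $L$, replacing $\Omega$ by $\Omega\cap\{|x|>2L\}$ changes its volume by $O(1)$ and increases its perimeter by at most $O(1)$. So it suffices to prove Theorem 5 for one model metric.

Integrals and vector operations in this section are Euclidean. For a set $E$ with reduced boundary $\partial^*E$ and outer normal $\nu$,
$$V(E)=\int_E\Big(1+\tfrac12\operatorname{tr}\sigma+O(\varphi^2)\Big),\qquad P(E)=\int_{\partial^*E}\Big(1+\tfrac12\big(\operatorname{tr}\sigma-\sigma(\nu,\nu)\big)+O(\varphi^2)\Big).\tag{2.1}$$
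We use the following elementary bounds, where $0<k<n$:
$$\int_E|x-z|^{-k}\le C|E|^{1-k/n},\qquad \mathcal H^{n-1}\big(\partial B_s(y)\cap B_\lambda(0)\big)\le C\min(s,\lambda)^{n-1},\tag{2.2}$$
$$\int_{\partial B_s(y)}\varphi^2\le C\sum_{\lambda\in2^{\mathbb Z}}\lambda^{-2\tau}\min(s,\lambda)^{n-1}\le Ce.\tag{2.3}$$
Given $B=B_s(y)$, write $\rho=|x-y|$ and $X=(x-y)/\rho$, and put
$$F_s(E)=P(E)-\frac{n-1}sV(E).$$

**Lemma 6.** As $s\to\infty$, uniformly in $y\in\mathbb R^n$,
$$F_s(B_s(y))=\omega s^{n-1}-\kappa m\,s\,w(y/s)+o(s).$$

*Proof.* The divergence theorem gives
$$\frac12\int_{\partial B}\big(\operatorname{tr}\sigma-\sigma(X,X)\big)-\frac{n-1}{2s}\int_B\operatorname{tr}\sigma=-\frac1{2s}\int_B(x-y)\cdot Y(\sigma),\tag{2.4}$$
and, for any $C^1$ vector field $U$,
$$2\int_B(x-y)\cdot U=\int_B(s^2-\rho^2)\operatorname{div}U.\tag{2.5}$$

Take $U^i=\sqrt{\det g}\,g^{ij}g^{kl}(\partial_kg_{jl}-\partial_jg_{kl})$. Then $U=Y(\sigma)+O(\ell^{-2\tau-1})$. The coordinate formula for scalar curvature gives
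$$q:=\operatorname{div}U=R\sqrt{\det g}+O(|\partial\sigma|^2).$$
Hence $q\in L^1(\mathbb R^n)$ and $\int q=4\kappa m$. By (2.1)–(2.5),
$$F_s(B)=\omega s^{n-1}-\frac s4\int_{\mathbb R^n}w\Big(\frac{x-y}s\Big)q(x)\,dx+O(e).$$
Since $|w((x-y)/s)-w(y/s)|\le\min(1,2|x|/s)$, dominated convergence finishes the proof. ∎

Now let $E\subset\mathbb R^n$ have finite perimeter and $|E|=\omega s^n$. Put
$$D=\mathcal H^{n-1}(\partial^*E)-n\omega s^{n-1}\ge0.$$
The theorem of Fusco–Julin [FJ, Theorem 1.1] provides a ball $B=B_s(y)$ with
$$s^{-n-1}|E\triangle B|^2+\int_{\partial^*E}|\nu-X|^2\le C(n)D.\tag{2.6}$$

**Lemma 7.** If $L$ is fixed sufficiently large, then for all such $E$ and $B$,
$$F_s(E)\ge F_s(B)+\tfrac12D-Ce.$$

*Proof.* Let $\eta\in(0,1)$, and take $L$ so large that $\varphi\le\eta/2$ and $|\sigma|\le1/2$. Put $\mathcal E=\eta D+e/\eta$. Until the last line of the proof, constants are independent of $\eta$, $L$ and $E$.

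The vector fields below are bounded and smooth away from $y$, with divergence $O(1+1/\rho)$. A cutoff argument justifies the divergence theorem for them on sets of finite measure and perimeter.

Since $\operatorname{div}X=(n-1)/\rho$ and $|E|=|B|$,
$$\frac12\int_{\partial^*E}|\nu-X|^2=D+(n-1)\int_{E\triangle B}\Big|\frac1\rho-\frac1s\Big|.$$
Therefore
$$\int_{E\triangle B}\Big|\frac1\rho-\frac1s\Big|\le CD.\tag{2.7}$$

*Step 1: boundary errors.* We have $1=X\cdot\nu+\frac12|\nu-X|^2$ and
$$|\operatorname{div}(\varphi^2X)|\le C(|x|^{-2\tau-1}+\rho^{-2\tau-1}).$$
So (2.2) and (2.6) give $\int_{\partial^*E}\varphi^2\le Ce+C\eta^2D$. Using $\varphi|\nu-X|\le\eta|\nu-X|^2+\varphi^2/\eta$, we obtain
$$\int_{\partial^*E}\big(\varphi^2+\varphi|\nu-X|\big)\le C\mathcal E.\tag{2.8}$$

*Step 2: bulk errors without derivatives.* Let $N=\{\varphi>\eta|s/\rho-1|\}$. Outside $N$ we have $\varphi/s\le\eta|1/\rho-1/s|$.

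On $N$ we have $\rho<2s$ and $|\rho-s|<2s\varphi/\eta$. Integrating (2.2) in $\rho$ gives
$$|N\cap\{\lambda\le|x|<2\lambda\}|\le C\eta^{-1}s\lambda^{-\tau}\min(s,\lambda)^{n-1}.$$
Summing as in (2.3), we find $\int_N\varphi/s\le Ce/\eta$. Also $\varphi/\rho\le\varphi/s+\eta|1/\rho-1/s|$ everywhere. Together with (2.7), this yields
$$\int_{E\triangle B}\Big(\frac\varphi s+\frac\varphi\rho\Big)\le C\mathcal E.\tag{2.9}$$

*Step 3: a Hardy-type estimate.* Consider
$$Z=\ell^{-\tau-1}x^\top,\qquad x^\top=x-(x\cdot X)X.$$
Then $Z\cdot X=0$ and $|Z|\le\varphi$. Moreover,
$$\operatorname{div}Z=\ell^{-\tau-1}\Big(n-1-(n-1)\frac{x\cdot X}\rho-(\tau+1)\frac{|x^\top|^2}{\ell^2}\Big)\ge(n-2-\tau)\frac\varphi\ell-(n-1)\frac\varphi\rho.$$
Apply the divergence theorem on $E\triangle B$. The field $Z$ is tangent to $\partial B$, and $|Z\cdot\nu|\le\varphi|\nu-X|$ on $\partial^*E$. Since $\tau<n-2$, estimates (2.8) and (2.9) give
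$$\int_{E\triangle B}\frac\varphi\ell\le C\mathcal E.\tag{2.10}$$

*Step 4: comparison.* Let $f=\frac12(\operatorname{tr}\sigma-\sigma(X,X))$. On $\partial^*E$,
$$\tfrac12\big(\operatorname{tr}\sigma-\sigma(\nu,\nu)\big)=fX\cdot\nu+O(\varphi|\nu-X|).$$
By (2.1), (2.3) and (2.8),
$$P(E)-P(B)=D+\int(\chi_E-\chi_B)\operatorname{div}(fX)+O(\mathcal E).$$
Since $|\operatorname{div}(fX)|\le C(\varphi/\ell+\varphi/\rho)$, the integral is $O(\mathcal E)$ by (2.9) and (2.10). Similarly,
$$|V(E)-V(B)|\le C\int_{E\triangle B}\varphi\le Cs\,\mathcal E.$$
Thus $F_s(E)-F_s(B)\ge D-C\eta D-Ce/\eta$. Now fix $\eta$ with $C\eta\le1/2$. ∎

*Proof of Theorem 5.* Let $r$ be the volume radius of $E$. By (2.2), $r=s(1+O(s^{-\tau}))$. The function $s\mapsto\omega s^{n-1}+(n-1)\omega r^n/s$ attains its minimum $n\omega r^{n-1}$ at $s=r$. Hence
$$\omega s^{n-1}+\frac{n-1}sV(E)=n\omega r^{n-1}+O(e).$$
Also $w(y/s)=w(y/r)+o(1)$ uniformly in $y$, and $r^{-n-1}|B_s(y)\triangle B_r(y)|^2=O(e)$. The theorem follows from Lemmas 6 and 7 and (2.6). ∎

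The same computation shows that a ball $B_s(y)$ with volume radius $r$ satisfies, uniformly in $y$,
$$P(B_s(y))=n\omega r^{n-1}-\kappa m\,r\,w(y/r)+o(r).\tag{2.11}$$

## 3. Proof of Theorem 1

For sets containing a neighborhood of $\mathcal B_{2L}$, passing to the model metric preserves perimeter and capacity, and changes volume by a constant. So we work in the model.

At fixed volume, $m_p(K)$ is decreasing in $c_p(K)$. Moreover, for bounded $\mu$ and $r\to\infty$,
$$c_p(K)=r-\gamma\mu r^{3-n}\quad\Longrightarrow\quad m_p(K)=\mu+o(1).\tag{3.1}$$
Write $m_+=\max(m,0)$. For $p=1$ we have $\gamma=1/2$, and Theorem 5 and (2.11) give $m\le\mathfrak m_1\le m_+$.

### 3.1. An upper bound for $p>1$

We use classical symmetrization, as in [J, BFM]. Put $p'=p/(p-1)$ and $b=a+n-2$. For a bounded measurable function $\beta$ on $[r,\infty)$, let
$$J_\beta(\lambda)=n\omega\lambda^{n-1}-\kappa\beta(\lambda)\lambda,\qquad\bar\beta=b\int_1^\infty\beta(rt)\,t^{-b-1}dt.$$
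Since $p'(n-1)/2=\gamma b$, we have
$$J_\beta^{-p'}n\omega\lambda^{n-1}=(n\omega)^{-1/(p-1)}\lambda^{-a-1}\big(1+\gamma b\beta\lambda^{2-n}+O(\lambda^{4-2n})\big).$$
Integration gives
$$\Big(\int_r^\infty J_\beta^{-p'}n\omega\lambda^{n-1}d\lambda\Big)^{1-p}=n\omega a^{p-1}\Big(r-\gamma(\bar\beta+o(1))r^{3-n}\Big)^{n-p}.\tag{3.2}$$

Let $K$ have volume radius $r$, and let $u$ be admissible. For $0<t<1$, let $v(t)$, $A(t)$ and $\lambda(t)\ge r$ be the volume, perimeter and volume radius of $\{u>t\}$. At regular values, Hölder's inequality gives
$$A^p\le(-v')^{p-1}\int_{\{u=t\}}|\nabla u|^{p-1}.$$
Suppose that $A(t)\ge J(\lambda(t))$ for almost every $t$, where $J$ is a positive Borel function. The coarea formula and Hölder's inequality in $t$ give
$$\int|\nabla u|^p\,dV\ge\Big(\int_0^1A^{-p'}(-v')\,dt\Big)^{1-p}\ge\Big(\int_r^\infty J^{-p'}n\omega\lambda^{n-1}d\lambda\Big)^{1-p}.\tag{3.3}$$
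By Theorem 5 we may take $J=J_\beta$ with $\beta=m_++o(1)$. Thus, uniformly over compact sets,
$$c_p(K)\ge r-\gamma(m_++o(1))r^{3-n}.\tag{3.4}$$
In particular, $\mathfrak m_p\le m_+$.

### 3.2. Lower bounds

Let $p>1$ and $K=\overline{B_s(y)}$. Put
$$I_k(t)=\int_{\partial B_t(y)}|d\rho|_g^k\sqrt{\det g}\;d\mathcal H^{n-1}.$$
Then $I_0=\frac d{dt}V(B_t(y))$ and $I_1=P(B_t(y))$. Minimizing the energy over functions of $\rho$ gives
$$\operatorname{Cap}_p(K)\le\Big(\int_s^\infty I_p^{-1/(p-1)}dt\Big)^{1-p}.$$
By (2.3),
$$I_k=n\omega t^{n-1}\big(1+\alpha_0+k\alpha_1+O(t^{-2\tau})\big),$$
where $\alpha_0,\alpha_1=O(t^{-\tau})$ do not depend on $k$. Hence
$$I_p^{-1/(p-1)}=I_1^{-p'}I_0\,\big(1+o(t^{2-n})\big).$$
Change variables to the volume radius and apply (2.11), (3.2) and (3.1). We obtain
$$m_p(K)\ge m\,b\int_1^\infty w\Big(\frac y{rt}\Big)t^{-b-1}dt-o(1).$$

Taking $y=0$ gives $\mathfrak m_p\ge m$. This completes the proof when $m\ge0$.

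Balls with $|y|=s-\sqrt s$ also exhaust $\mathbb R^n$. They give
$$\mathfrak m_p\ge m\,b\int_1^\infty(1-t^{-2})t^{-b-1}dt=\frac{2m}{b+2}=\frac{2(p-1)}{p(n-1)}m.\tag{3.5}$$

For $1\le p<2$ we use the construction of [JLU]. Given a compact ball $K_0$, let $K=K_0\cup\overline{B_s(y)}$, with $|y|$ sufficiently large depending on $s$. Then $V(K)\ge\omega s^n$, and subadditivity gives $c_p(K)^{n-p}\le s^{n-p}+C(K_0)$. Hence
$$m_p(K)\ge-C(K_0)s^{p-2},$$
and the right side tends to $0$ as $s\to\infty$. Iterating this construction gives an exhaustion showing that $\mathfrak m_p\ge0$. This settles the case $m<0$, $p<2$.

### 3.3. The upper bound for $m<0$ and $p\ge2$

Let $K=K_j$ be an exhaustion along which $m_p(K_j)$ is bounded below. Choose admissible functions $u=u_j$ whose energy is within $o(r^{2-p})$ of $\operatorname{Cap}_p(K)$. By (3.1),
$$\int|\nabla u|^p\,dV\le n\omega a^{p-1}r^{n-p}+Cr^{2-p}.\tag{3.6}$$

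*Step 1: the level sets are almost concentric balls.* Fix $\delta>0$. Suppose that $A(t)\ge(1+\delta)n\omega\lambda(t)^{n-1}$ whenever $\lambda(t)\le(1+\delta)r$. Then (3.3), with Theorem 5 applied to the other levels, contradicts (3.6) for large $j$.

So there are superlevel sets with volume radius $(1+o(1))r$ and perimeter at most $(1+o(1))n\omega r^{n-1}$. They contain $K$. Applying Theorem 5 to them, we find points $y=y_j$ with
$$|K\triangle B_r(y)|=o(r^n).$$

Let $\tilde u(z)=u(y+rz)$. Since $g\to\delta$ uniformly outside $K_j$, the Euclidean $p$-energy of $\tilde u$ is at most $n\omega a^{p-1}+o(1)$. Every weak limit in $\dot W^{1,p}(\mathbb R^n)$ equals $1$ on $B_1(0)$. It is therefore the unique minimizer $\min(1,|z|^{-a})$.

The energies converge, so the convergence is strong in $\dot W^{1,p}$, and hence in measure. Consequently, for each fixed $T$,
$$|\{u>t\}\triangle B_{\lambda(t)}(y)|=o(r^n)\quad\text{uniformly over all $t$ with }\lambda(t)\le Tr.\tag{3.7}$$
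Indeed, such levels stay away from $0$. For levels tending to $1$, use the inclusions $K\subset\{u>t\}\subset\{u>1-\delta\}$.

*Step 2: $\limsup|y|/r\le1$.* Suppose instead that $|y|\ge(1+2\delta)r$ along a subsequence. Fix $(1+\delta)^{-a}<t_0<t_1<1$. For $t\in[t_0,t_1]$, put
$$f_t=t+\frac{|x|^2}{\delta^2r^2},\qquad z_t=(u-f_t)_+,\qquad h(t)=\frac{V(\{z_t>0\})}{r^n},\qquad N(t)=\int|\nabla z_t|^p\,dV.$$
The function $z_t$ is supported in $B_{\delta r}(0)$, so Step 1 gives $h(t_0)\to0$.

On any fixed ball, $z_t\ge(1-t_1)/2$ for large $j$. Thus $h(t_1)>0$, and the Sobolev inequality gives $\inf_tN(t)\to\infty$. For $t<t'$ it also gives
$$(t'-t)^p\,r^{n-p}h(t')^{1-p/n}\le CN(t).$$

Fix $\theta>0$. We claim that for large $j$, some $t\in[t_0,t_1]$ satisfies
$$r^{n-p}h(t)\le\theta N(t).\tag{3.8}$$
Otherwise, for all $t<t'$ in this interval,
$$h(t')\le\Big(\frac{Ch(t)}{\theta(t'-t)^p}\Big)^{n/(n-p)}.$$
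The exponent exceeds $1$ and $h(t_0)\to0$. De Giorgi's iteration along the levels $t_1-2^{-k}(t_1-t_0)$ then gives $h(t_1)=0$, a contradiction.

Take $t$ as in (3.8), and let $\hat u=\min(u,f_t)$. For $p\ge2$, vectors satisfy
$$|\xi+\zeta|^p\ge|\xi|^p+p|\xi|^{p-2}\langle\xi,\zeta\rangle+c|\zeta|^p.$$
On $B_{\delta r}(0)$ we have $|\operatorname{div}_g(|\nabla f_t|^{p-2}\nabla f_t)|\le Cr^{-p}$. Apply the vector inequality on $\{z_t>0\}$ with $\xi=\nabla f_t$ and $\zeta=\nabla z_t$, and integrate by parts:
$$\int|\nabla u|^p\,dV\ge\int|\nabla\hat u|^p\,dV+cN(t)-Cr^{n-p}h(t).$$

The function $\hat u$ equals $1$ on the compact set $K\cap\{z_t=0\}$, whose volume is at least $(\omega-h(t))r^n$. By (3.4),
$$\int|\nabla\hat u|^p\,dV\ge n\omega a^{p-1}r^{n-p}-Cr^{n-p}h(t)-Cr^{2-p}.$$
Combining these estimates with (3.6) and (3.8) gives
$$(c-C\theta)N(t)\le Cr^{2-p}\le C,$$
with constants independent of $\theta$. For small $\theta$, this contradicts $\inf_tN(t)\to\infty$.

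*Step 3: conclusion.* Fix $T>1$. We claim that $A(t)\ge J_\beta(\lambda(t))$, where
$$\beta(\lambda)=m\,(1-r^2/\lambda^2)\,\chi_{[r,Tr]}(\lambda)+o(1).$$
For $\lambda>Tr$, this follows from Theorem 5 because $m<0$.

For $\lambda\le Tr$, it is immediate if $A(t)\ge n\omega\lambda^{n-1}+\kappa|m|\lambda$. Otherwise, the point $y'$ that Theorem 5 assigns to $\{u>t\}$ satisfies $|\{u>t\}\triangle B_\lambda(y')|=o(r^n)$. By (3.7), $|y'-y|=o(r)$. Step 2 then gives $w(y'/\lambda)\ge1-r^2/\lambda^2-o(1)$, and the claim follows from Theorem 5.

Now (3.1)–(3.3) yield
$$\limsup_{j\to\infty}m_p(K_j)\le m\,b\int_1^T(1-t^{-2})t^{-b-1}dt.$$
Letting $T\to\infty$ gives the reverse of (3.5). This proves Theorem 1. ∎

## 4. Proofs of Theorem 2 and Corollary 3

Let $\mathcal A=\{1/4<|x|<3\}$. We use the following standard consequence of the $\varepsilon$-regularity theorem for almost minimizers [B, DS]. It holds in every dimension.

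> Suppose that $g_k\to\delta$ in $C^1(\mathcal A)$, that $B_{1/2}(0)\subset E_k\subset B_2(0)$, and that $|E_k\triangle B_1(0)|\to0$. Suppose that, for a fixed $\Lambda$, we have $P_{g_k}(E_k)\le P_{g_k}(F)+\Lambda|E_k\triangle F|$ whenever $E_k\triangle F\Subset\mathcal A$. Then, for large $k$, the boundaries $\partial E_k$ are radial graphs, and they converge to the unit sphere in $C^{1,\alpha}$ for some $\alpha\in(0,1)$.

Let $m>0$, and consider the penalized functional
$$G(\Omega)=P(\Omega)+\frac{2n}r\,|V(\Omega)-\omega r^n|.$$
Let $\Omega$ minimize $G$ among subsets of $\mathcal B_T$, where $3r\le T\le\infty$ and $\mathcal B_\infty=M$. We study an arbitrary sequence of such minimizers with $r\to\infty$.

*Step 1: centering.* Put $\Phi(t)=n\omega t^{n-1}-\kappa mt$. Comparison with a centered ball, using (2.11), gives
$$G(\Omega)\le\Phi(r)+o(r)\le n\omega r^{n-1}.$$
So the volume radius $t$ of $\Omega$ satisfies $|t^n-r^n|\le r^n/2$. In this range,
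$$0\le\frac{\Phi'(t)}{n\omega t^{n-1}}\le\frac{n-1}t\le\frac nr .$$
Hence $|\Phi(t)-\Phi(r)|\le\frac nr|V(\Omega)-\omega r^n|$. Theorem 5 now gives
$$\frac nr|V(\Omega)-\omega r^n|+\kappa mt\min\Big(1,\frac{|y|^2}{t^2}\Big)+c\,t^{-n-1}|\Omega\triangle B_t(y)|^2\le o(r).$$
Thus $t/r\to1$, $y/r\to0$, and $V(\Omega\triangle\mathcal B_r)=o(r^n)$.

*Step 2: confinement.* Let $\operatorname{Per}(F)$ be the full perimeter of $F\subset M$, including its trace on $\partial M$. Then $P(\Omega)=\operatorname{Per}(W)$, where $W=M\setminus\Omega$. The Sobolev inequality on the end and the Poincaré inequality on a compact connected core give
$$V(F)^{1-1/n}\le C\operatorname{Per}(F)$$
for all sets $F$ of finite volume.

Put $h(t)=V(W\cap\mathcal B_t)$ for $r/2\le t\le3r/4$. Comparison with $\Omega\cup\mathcal B_t$ gives
$$\operatorname{Per}(W)\le\operatorname{Per}(W\setminus\mathcal B_t)+2nh/r.$$
For almost every $t$, slicing gives
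$$\operatorname{Per}(W\cap\mathcal B_t)+\operatorname{Per}(W\setminus\mathcal B_t)\le\operatorname{Per}(W)+Ch'(t).$$
Therefore $h^{1-1/n}\le Ch'+Ch/r$. Since $h=o(r^n)$, the last term can be absorbed. If $h(r/2)>0$, integration yields $h(3r/4)\ge cr^n$, which is false. So $\mathcal B_{r/2}\subset\Omega$ up to a null set.

Apply the same argument to $V(\Omega\setminus\mathcal B_t)$ on $[3r/2,2r]$, with the competitor $\Omega\cap\mathcal B_t$. It gives $\Omega\subset\mathcal B_{2r}$.

*Step 3: regularity and volume.* Scale by $1/r$ and fill in the core. The regularity statement above applies. So the outer boundary is a radial graph converging to the unit sphere in $C^{1,\alpha}$.

This boundary is stationary for volume-preserving variations. It is therefore smooth, with constant rescaled mean curvature $H$. Testing the first variation with the vector field $x$ shows that $H\to n-1$. If $V(\Omega)\ne\omega r^n$, stationarity of $G$ would force $H=\pm2n$. Hence $V(\Omega)=\omega r^n$ for large $r$.

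*Step 4: existence.* For finite $T$, minimizers exist by compactness and lower semicontinuity. By Step 2, the minimum is independent of $T\ge3r$ when $r$ is large.

Any set of finite volume and perimeter can be truncated along coordinate spheres on which its slices have area tending to zero. So this minimum is also the infimum of $G$ over all sets.

By Step 3, a minimizer is an isoperimetric region of volume $\omega r^n$. It follows that every isoperimetric region of that volume minimizes $G$ with $T=\infty$, so Steps 1–3 apply to it. This proves Theorem 2. ∎

*Proof of Corollary 3.* By density estimates, a noncompact area-minimizing boundary has infinite area. So the perimeters of the approximating isoperimetric regions tend to infinity. The isoperimetric profile is bounded on bounded intervals, so their volumes also tend to infinity.

If $m>0$, Theorem 2 shows that their limit is all of $M$, a contradiction. Hence $m\le0$.

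The positive mass theorem states that, under the hypotheses of the corollary, $m\ge0$, with equality only for Euclidean space. See [SY], and [BW] for all dimensions. The case of minimal boundary follows by doubling; see also [BZ]. ∎

## 5. Proof of Theorem 4

### 5.1. Uniqueness

By Theorem 2, it suffices to prove the following statement. Suppose that two sequences of constant mean curvature spheres enclose the same volumes $\omega r^n\to\infty$, and that both converge to the unit sphere in $C^{1,\alpha}$ after scaling. Then they eventually coincide.

We work in the rescaled picture and write $\sigma$ for $\sigma(r\,\cdot)$. Put $\varepsilon=r^{-\tau}$ and $\mu=r^{2-n}$. Then
$$\|\sigma\|_{C^2(\mathcal A)}\le C\varepsilon,\qquad\varepsilon^2=o(\mu).$$
The function $Q(\sigma)=\operatorname{div}Y(\sigma)$ differs from the rescaled scalar curvature by $O(\varepsilon^2)$. Before rescaling, it is integrable on the end. So on radial graphs $\Sigma$ converging to the unit sphere,
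$$Q(\sigma)\le(\Theta+o(1))\mu,\qquad\int_\Sigma Y(\sigma)\cdot\nu=(4\kappa m+o(1))\mu.\tag{5.1}$$

*Step 1: an a priori estimate.* Write one of the spheres as
$$\Sigma(\xi,u)=\{\xi+(1+u(\theta))\theta:\theta\in\mathbb S^{n-1}\},$$
where $\xi$ is the Euclidean barycenter of the enclosed set. Then $\xi\to0$ and $u\to0$ in $C^{1,\alpha}$. The volume and barycenter conditions read
$$\int(1+u)^n=n\omega+O(\varepsilon),\qquad\int(1+u)^{n+1}\theta=0.\tag{5.2}$$

Let $N=\|u\|_{C^{2,\alpha}}$. By (5.2), the projections of $u$ to spherical harmonics of degrees $0$ and $1$ are $O(\varepsilon)+o(1)N$. Since the mean curvature equation is quasilinear,
$$\|\Delta u+(n-1)u+H-(n-1)\|_{C^{0,\alpha}}\le C\varepsilon+o(1)N.$$
Integration over the sphere bounds $|H-(n-1)|$ by $C\varepsilon+o(1)N$. Schauder estimates then bound $N$ in the same way. Thus
$$\|u\|_{C^{2,\alpha}}+|H-(n-1)|\le C\varepsilon.\tag{5.3}$$

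*Step 2: translations.* Let $\Sigma=\Sigma(\xi,u)=\partial E$ be any graph, and $H$ any constant, such that $\xi=o(1)$ and (5.3) holds. For $\zeta\in\mathbb R^n$,
$$\frac{d^2}{dt^2}\Big|_{t=0}(P-HV)(E+t\zeta)=\mathcal T_\Sigma(\sigma)+O(\varepsilon^2|\zeta|^2),$$
where
$$\mathcal T_\Sigma(\sigma)=\frac12\int_\Sigma\Big(\operatorname{tr}\partial_\zeta^2\sigma-(\partial_\zeta^2\sigma)(\nu,\nu)-(n-1)(\zeta\cdot\nu)\,\partial_\zeta\operatorname{tr}\sigma\Big).$$

For the round sphere $S=\partial B_1(\xi)$ and any symmetric $C^2$ tensor $\tilde\sigma$ defined near $S$,
$$\mathcal T_S(\tilde\sigma)=\frac{|\zeta|^2}2\int_SY(\tilde\sigma)\cdot\nu-\frac12\int_S(\zeta\cdot\nu)^2Q(\tilde\sigma).\tag{5.4}$$
To see this, extend $\tilde\sigma$ to $\mathbb R^n$. By (2.5), the right side of (2.4) equals $-\frac14\int_{B_1(\xi)}(1-|x-\xi|^2)Q(\tilde\sigma)$. Differentiating both sides of (2.4) twice in $\xi$, in the direction $\zeta$, gives (5.4).

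Define $\Psi(\xi+t\theta)=\xi+(t+u(\theta))\theta$ near $S$, and apply (5.4) to $\tilde\sigma_{ij}=\sigma_{ij}\circ\Psi$. Since $\|\Psi-\mathrm{id}\|_{C^2}\le C\varepsilon$,
$$\partial^k\tilde\sigma=(\partial^k\sigma)\circ\Psi+O(\varepsilon^2)\qquad(k\le2).$$
The normals and area elements of $S$ and $\Sigma$ differ by $O(\varepsilon)$. So (5.4) holds for $(\Sigma,\sigma)$ with error $O(\varepsilon^2|\zeta|^2)$. Using (5.1) and $\int_S(\zeta\cdot\nu)^2=\omega|\zeta|^2$, we get
$$\frac{d^2}{dt^2}\Big|_{t=0}(P-HV)(E+t\zeta)\ge\frac\omega2\big(2n(n-1)m-\Theta-o(1)\big)\mu|\zeta|^2\ge c\mu|\zeta|^2.\tag{5.5}$$

*Step 3: convexity.* Let the two spheres be $\partial E_i=\Sigma(\xi_i,u_i)$ for $i=0,1$, labeled so that $P(E_1)\le P(E_0)$. Put $\zeta=\xi_1-\xi_0$ and $v=u_1-u_0$. Let $E_t$ be the set bounded by $\Sigma(\xi_0+t\zeta,u_0+tv)$. Write $\|v\|$ for the $H^1$ norm.

Subtracting the barycenter conditions in (5.2) gives $|\int v\theta|\le C\varepsilon\|v\|$. Moreover,
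$$\frac d{dt}V(E_t)=\int v+O\big(\varepsilon(|\zeta|+\|v\|)\big).$$
Since $V(E_0)=V(E_1)$, it follows that $|\int v|\le C\varepsilon(|\zeta|+\|v\|)$. Expanding in spherical harmonics, we obtain
$$\int\big(|\nabla v|^2-(n-1)v^2\big)\ge c\|v\|^2-C\varepsilon^2|\zeta|^2.\tag{5.6}$$

Let $H_0$ be the mean curvature of $\partial E_0$, and put $j(t)=P(E_t)-H_0V(E_t)$. Split $j$ into its Euclidean part and a remainder.

- The Euclidean part is translation invariant. By (5.3), its second derivative is the left side of (5.6) plus $O(\varepsilon\|v\|^2)$.
- The second derivative of the remainder is the integral over $\mathbb S^{n-1}$ of a quadratic form in $(\zeta,v,\nabla v)$. Its coefficients are $O(\varepsilon)$, because $\|\sigma\|_{C^2}\le C\varepsilon$. The part quadratic in $\zeta$ is the translation derivative (5.5) at $E_t$.

Therefore, for large $r$ and all $t\in[0,1]$,
$$j''\ge c\|v\|^2+c\mu|\zeta|^2-C\varepsilon\|v\|^2-C\varepsilon|\zeta|\|v\|-C\varepsilon^2|\zeta|^2\ge c'\big(\|v\|^2+\mu|\zeta|^2\big).$$
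The last step uses $\varepsilon^2=o(\mu)$. But $j'(0)=0$ and $j(1)\le j(0)$. Hence $\zeta=0$ and $v=0$. This proves (a). ∎

**Remark.** Under $C^3$ decay and $R=o(|x|^{-n})$, Eichmair–Koerber [EK2] construct a canonical constant mean curvature foliation whose rescaled leaves converge to the unit sphere. The argument above shows that, when $m>0$, its far leaves are exactly the boundaries of the large isoperimetric regions.

### 5.2. Sharpness

Put $\lambda=\Theta/(2(n-1))\ge nm$. Choose $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le\chi(0)=1$. Choose a smooth nondecreasing function $\psi$ on $[0,\infty)$ that vanishes where $\rho^{n-2}\le4m$, tends to $m$ at infinity, and satisfies
$$\psi'(\rho)=\frac\lambda\rho\sum_{k\ge2}\chi\big(k^2(2^{-k}\rho-1)\big)\qquad\text{for large }\rho.$$
This is possible because the $k$-th term has integral $O(k^{-2})$. The terms have disjoint supports, and $\psi<m$ everywhere. On $\mathbb R^n$, with $\rho=|x|$, let
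$$g=\frac{d\rho^2}{1-2\psi(\rho)\rho^{2-n}}+\rho^2g_{\mathbb S^{n-1}}.$$

We have $\psi^{(i)}=O(\rho^{-i}(\log\rho)^{2i})$ for every $i$. So $g$ is asymptotically flat to all orders, at every rate $\tau<n-2$. Its mass is $m$. Its scalar curvature
$$R=2(n-1)\rho^{1-n}\psi'$$
is nonnegative and integrable, and $\limsup\rho^nR=\Theta$.

On the centered sphere of radius $\rho$, the first nonzero eigenvalue of $-\Delta$ is $(n-1)/\rho^2$. The potential in the stability operator is
$$|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)=\frac{n-1}{\rho^2}\Big(1+\frac{\rho\psi'-n\psi}{\rho^{n-2}}\Big).$$
At $\rho=2^k$ with $k$ large, we have $\rho\psi'=\lambda>n\psi$. This sphere is therefore unstable under volume-preserving variations, and so it is not isoperimetric.

By Theorem 2, there is an isoperimetric region of the same volume, bounded by a radial graph. That graph is not a centered sphere, so its rotations give infinitely many isoperimetric regions of this volume. This proves (b). ∎
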